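\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rk}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\renewcommand\H{{\mathbb H}}
\newcommand\Q{\mathcal{Q}}
\newcommand\U{\mathcal{U}}
\newcommand\Oo{\mathcal{O}}
\newcommand\sym{\mathfrak{sym}}
\newcommand\ot{\otimes}
\newcommand\La{\Lambda}
\newcommand\db{\bar\partial}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\End{End}
\DeclareMathOperator\rank{rk}

\begin{document}

\title[Deformations of Quaternion K\"ahler Structures]
{Deformations in the Large of\\ Quaternion K\"ahler Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
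We prove that on a closed manifold of dimension $4n\ge8$ every quaternionic
structure that can be deformed to a quaternion K\"ahler one is itself quaternion
K\"ahler, with the same sign of the scalar curvature. If this curvature is
nonzero, the deformation is trivial. In all cases the symmetry algebra is
constant along the deformation. For the Ricci-flat case we show that a compact
hypercomplex manifold bimeromorphic to a K\"ahler manifold is hyper-K\"ahler.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{S1}

Let $M$ be a manifold of dimension $4n\ge8$. A \emph{quaternionic structure} on
$M$ is a subbundle $Q\subset\End(TM)$ that is locally spanned by anticommuting
almost complex structures $I,J,K=IJ$ and is preserved by some torsion-free
connection. A $Q$-Hermitian metric is \emph{quaternion K\"ahler} if its
Levi-Civita connection preserves $Q$. Such a metric is Einstein. We allow zero
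scalar curvature, in which case the metric is locally hyper-K\"ahler. A
\emph{hypercomplex structure} is a global triple $I,J,K$ as above consisting of
integrable structures. It is parallel for a unique torsion-free connection, the
Obata connection, and is \emph{hyper-K\"ahler} when this connection is Riemannian.

Kruglikov and Winther \cite{KW} determined the symmetry gap for almost
quaternion-Hermitian structures. The maximal symmetry dimension belongs to the
quaternion K\"ahler space forms. For $n>2$ the next one, $2n^2+n+4$, is reached by
models in which $Q$ is quaternionic but the metric is not quaternion K\"ahler.
Thus one can leave the quaternion K\"ahler class and keep a lot of symmetry. We ask
whether on a closed manifold one can leave this class continuously, and whether
symmetry can be gained in the process.

Within the class much is known. Quaternion K\"ahler metrics of nonzero scalar
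curvature on closed manifolds are rigid, by LeBrun \cite{L} and Horan \cite{Ho}.
The LeBrun--Salamon conjecture, that those of positive scalar curvature are Wolf
spaces, was settled in 2026 \cite{OAI,HLW}. These results say nothing about
limits of the underlying quaternionic structures, and complex geometry shows what
could go wrong. The twistor space of the Wolf space $\mathrm{Gr}_4^+(7,\R)$
degenerates to a smooth non-homogeneous Fano manifold with a larger automorphism
group \cite{PP}. The rigidity theorem of Hwang and Mok \cite{HM}, to which this is
the exception, assumes that the limit is K\"ahler. A smooth limit of
hyper-K\"ahler manifolds need not be K\"ahler, cf.\ \cite{Y}. We show that none of
this occurs for quaternionic structures.

From now on $M$ is closed and connected. Let $\Q(M)$ be the space of quaternionic
structures on $M$ with the $C^\infty$ topology. Let $\Q^+,\Q^0,\Q^-$ be the subsets
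of structures admitting a quaternion K\"ahler metric of positive, zero and negative
scalar curvature.

\begin{theorem}\label{ThA}
Let $\dim M=4n\ge8$. Each of the sets $\Q^+,\Q^0,\Q^-$ is open and closed in
$\Q(M)$. The connected component of a structure $Q\in\Q^\pm$ is its orbit under
the diffeomorphisms isotopic to the identity.
\end{theorem}

The dimension restriction is necessary. For $n=1$ quaternionic structures are
understood as self-dual conformal structures, and bending a closed hyperbolic
4-manifold \cite{JM} produces conformally flat structures with no Einstein metric.

The hardest part of Theorem \ref{ThA} is that $\Q^0$ is closed. It rests on our
second result. A compact complex manifold is of \emph{Fujiki class} if it is
bimeromorphic to a K\"ahler manifold.

\begin{theorem}\label{ThB}
Let $(M,I,J,K)$ be a compact hypercomplex manifold such that $(M,I)$ is of Fujiki
class. Then the hypercomplex structure $(I,J,K)$ is hyper-K\"ahler.
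\end{theorem}

When $(M,I)$ is K\"ahler this statement was conjectured by Verbitsky \cite{V1},
who proved that $(M,I)$ is then holomorphically symplectic. Tori were treated in
\cite{PV}. The K\"ahler case is not enough for Theorem \ref{ThA}, because limits
are only known to be of Fujiki class.

Denote by $\sym$ the Lie algebra of global infinitesimal symmetries.

\begin{cor}
Let $Q'$ belong to the connected component of $Q\in\Q^\epsilon$. Then
$\sym(M,Q')\simeq\sym(M,Q)$. Unless $(M,Q)\simeq\H P^n$, every $Q'$-Hermitian metric
$g'$ satisfies
$$
\dim\sym(M,g',Q')\le\begin{cases}n^2+4n+3,&\epsilon=+;\\ b_1(M),&\epsilon=0;\\
0,&\epsilon=-.\end{cases}
$$
\end{cor}

Openness is proved in Section \ref{S2} by twistor methods that are largely
classical. Limits are analysed in Section \ref{S3}. Theorem \ref{ThB} is proved in
Section \ref{S4}, and the remaining claims in Section \ref{S5}.

We use several preprints of 2026, each stated where it is needed. The
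LeBrun--Salamon conjecture enters the openness of $\Q^+$ and the numerical bound in
the Corollary. The papers \cite{HX,T2} enter Theorem \ref{ThB}, which together with
\cite{LS} gives the closedness of $\Q^0$. The rest, in particular the whole negative
case, is independent of them.

\section{Small deformations}\label{S2}

Let $p:Z\to M$ be the twistor space of $Q$, i.e.\ the sphere bundle of $Q$ with
its natural complex structure \cite{S2}. Its fibres are rational curves with normal
bundle $\Oo(1)^{2n}$, and the antipodal map $\iota$ is antiholomorphic. A smooth
family of quaternionic structures through $Q$ has a Kodaira--Spencer map with
values in the real part $H^1(Z,TZ)^\iota$.

\subsection{Complete families}

\begin{lem}\label{complete}
Let $Q_t$, $t\in\R^d$, be a smooth family with $Q_0=Q$ whose Kodaira--Spencer map at
$0$ is onto $H^1(Z,TZ)^\iota$. Then every $Q'$ close to $Q$ is the pull-back of some
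$Q_t$ by a diffeomorphism close to the identity.
\end{lem}

\begin{proof}
Identify nearby bundles $Q'$ with $Q$ isometrically. Their twistor spaces become
complex structures on $Z$ for which $\iota$ is antiholomorphic. Kuranishi's
construction \cite{Ku} moves each nearby complex structure into a slice, on which
it is determined by a point of $H^1(Z,TZ)$. If we use an $\iota$-invariant metric,
the construction commutes with $\iota$, so this point is real. The points given by
the family $Q_t$ fill a neighbourhood of $0$ in $H^1(Z,TZ)^\iota$, by the submersion
theorem.

Hence there is an $\iota$-equivariant biholomorphism $Z'\to Z_t$ close to the
identity. It sends twistor fibres to $\iota$-invariant curves close to twistor
fibres. By Kodaira's completeness theorem such curves are themselves fibres. So the
map descends to $M$, and it identifies $Q'$ with $Q_t$.
\end{proof}

\subsection{Nonzero scalar curvature}

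We use the $EH$-formalism, in which $TM\ot\C=E\ot H$ locally. The negative case
below is a vanishing theorem of the type found in \cite{Ho,NN,SW}. We include the
argument since it shows where $n\ge2$ is used.

\begin{prop}\label{rigid}
If $Q\in\Q^\pm$, then $H^1(Z,TZ)=0$. Consequently every structure close to $Q$ is
its pull-back by a diffeomorphism close to the identity.
\end{prop}

\begin{proof}
The second claim follows from the first and Lemma \ref{complete} with $d=0$. If the
scalar curvature $s$ is positive, then $M$ is a Wolf space \cite{OAI,HLW}. So $Z$ is
rational homogeneous and Bott's theorem \cite{Bo} gives the vanishing.

Let $s<0$. By \cite{S1} there is an exact sequence
$0\to p^*E\ot\Oo(1)\to TZ\to\Oo(2)\to0$. It suffices to show
$H^1(Z,p^*F\ot\Oo(m-1))=0$ for $(F,m)=(E,2)$ and $(\C,3)$. The Penrose transform
\cite{S2,NN} identifies this group with the first cohomology of the elliptic complex
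$$
F\ot S^{m-1}H\to F\ot E\ot S^mH\to F\ot\La^2E\ot S^{m+1}H\to\cdots
$$
Let $\phi$ be a harmonic section of $V=F\ot E\ot S^mH$. Decompose $\nabla\phi$ by means
of $E\ot E=S^2E\oplus\La^2_0E\oplus\C$ and $H\ot S^mH=S^{m+1}H\oplus S^{m-1}H$, leaving
the factor $F$ aside. Harmonicity kills all components except those in
$$
S^2E\ot S^{m+1}H,\qquad S^2E\ot S^{m-1}H,\qquad \La^2_0E\ot S^{m-1}H.
$$
Let $x,y,z$ be their squared $L^2$ norms.

Let $b=\sum\beta_j\ot b_j$ be a parallel endomorphism of $T^*M\ot V$ with all
$\beta_j$ skew. Integration by parts expresses
$\int\langle b\nabla\phi,\nabla\phi\rangle$ through the curvature of $V$ evaluated on
the $\beta_j$. First let $\beta_j$ be an orthonormal basis of
$S^2H\subset\La^2TM$, with $b_j$ the same elements acting on $S^mH$. Up to a factor,
$b$ has eigenvalue $m$ on $S^{m+1}H$ and $-(m+2)$ on $S^{m-1}H$. The curvature on
$S^2H$ is a multiple of $s$, so
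$$
mx-(m+2)(y+z)=-c\,s\,m(m+2)\|\phi\|^2 .
$$
The constant $c$ depends only on $n$. It is positive, as one sees from the twistor
sections of $S^mH$ on $\H P^n$.

Next do the same with $\La^2_0E\ot S^2H\subset\La^2TM$, acting on $E\ot S^mH$. The
previous eigenvalues get multiplied by $n-1$ on $S^2E$ and by $-(n+1)$ on
$\La^2_0E$. The curvature vanishes on this summand, so
$$
(n-1)\bigl(mx-(m+2)y\bigr)+(n+1)(m+2)z=0 .
$$
The two identities give $\frac{2n}{n-1}z=c\,s\,m\|\phi\|^2$. Thus $\phi=0$.
\end{proof}

\subsection{Zero scalar curvature}

\begin{prop}\label{open0}
The set $\Q^0$ is open.
\end{prop}

\begin{proof}
Suppose first that $M=T\times X_1\times\dots\times X_r$ is a product of a flat torus of
dimension $4k$ and simply connected irreducible hyper-K\"ahler manifolds. There is a
holomorphic fibration $f:Z\to\C P^1$ with fibres $M_\zeta$, and an exact sequence
\begin{equation}\label{seq}
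0\to T_f\to TZ\to f^*\Oo(2)\to0 .
\end{equation}
A class in $H^1(Z,f^*\Oo(2))$ is determined by its restrictions to the fibres. On
$M_\zeta$ the connecting map $H^1(\Oo)\to H^2(TM_\zeta)$ is the product with the
Kodaira--Spencer form of $f$, which is a parallel isomorphism $T^{0,1}\to T^{1,0}$.
Classes in $H^1(\Oo)$ are represented by parallel forms too, so this map is
injective. Hence $H^1(Z,T_f)\to H^1(Z,TZ)$ is onto.

Since $f_*T_f=\Oo(1)^{2k}$, we have $H^1(Z,T_f)=H^0(\C P^1,R^1f_*T_f)$. By the
K\"unneth formula and the local Torelli theorem \cite{Be}, $R^1f_*T_f$ is the
pull-back of the tangent bundle of the product of the period domains. It is the sum
of $\Oo(2)^{4k^2}$ and of the bundles $\Oo(2)^{b_2(X_i)-2}$.

Now vary the hyper-K\"ahler structure. On $T$ take all nearby constant triples
$(I,J,K)$, which depend on $12k^2$ parameters. On $X_i$ let the three K\"ahler classes
run through all nearby triples that are orthogonal and of the given length for the
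Beauville--Bogomolov form. This is possible by the local Torelli theorem and Yau's
theorem, and gives $3(b_2(X_i)-2)$ parameters. To first order these parameters are
determined by the variation of the periods of the fibres $M_\zeta$. Counting
dimensions, we obtain all real sections of $R^1f_*T_f$. So Lemma \ref{complete}
applies, and all nearby structures are hyper-K\"ahler.

In general $M$ has a finite Galois cover of the above form \cite{Be,B}. If $Q'$ is
close to $Q$, its lift comes from a hyper-K\"ahler structure. The corresponding
fibration $f'$ is the anticanonical map of the twistor space, so it is preserved by
the deck group. Therefore so is the Obata connection. Averaging the metric over the
deck group shows that $Q'\in\Q^0$.
\end{proof}

\section{Limits of quaternion K\"ahler structures}\label{S3}

\subsection{The Swann bundle}

We recall some facts from \cite{S2,Sw,PPS,BC}. Frames $(I,J,K)$ of $Q$ together with
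positive densities form a principal bundle $\U\to M$ with group $\H^*/\pm1$. It has a
natural hypercomplex structure, which depends smoothly on a finite jet of $Q$. Let
$\hat\nabla$ be its Obata connection. The principal action is generated by
$\xi,I\xi,J\xi,K\xi$, where the Euler field $\xi$ satisfies
$\hat\nabla\xi=\mathrm{id}$. The connection $\hat\nabla$ is flat iff $(M,Q)$ is locally
isomorphic to $\H P^n$.

Let $h$ be a parallel hyper-Hermitian symmetric form on $\U$, possibly degenerate, and
put $\varphi=h(\xi,\xi)$. Then
\begin{equation}\label{hess}
d\varphi=2h(\xi,\cdot),\qquad \hat\nabla d\varphi=2h .
\end{equation}
Suppose $\varphi>0$. The $h$-orthogonal complement of $\H\xi$ is a principal connection.
Projecting $\hat\nabla$ along it gives a torsion-free connection $\nabla^h$ on $M$ that
preserves $Q$. The horizontal part of $h/\varphi$ descends to a $\nabla^h$-parallel
$Q$-Hermitian form $g_h$. The curvature of $Q$ is a constant multiple of the triple
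$\omega_A=g_h(A\cdot,\cdot)$, $A=I,J,K$. So $p_1(Q)$ is represented by a nonzero multiple
of $\sum\omega_A^2$, and
\begin{equation}\label{p1}
p_1(Q)^n\ne0\ \text{ if $g_h$ is definite},\qquad
p_1(Q)^n=0\ \text{ if $g_h$ is degenerate}.
\end{equation}
Conversely, a quaternion K\"ahler metric $g$ of scalar curvature $s$ gives such a form
$h$ with $\varphi>0$. Here $\nabla^h$ is the Levi-Civita connection and $g_h$ is a
positive multiple of $sg$.

\subsection{The limit form}

Let $Q_k\in\Q^\epsilon$ converge to $Q\in\Q(M)$, and identify the Swann bundles. Scale
the forms $h_k$ to have norm one at a fixed point of $\U$. They are parallel for
convergent connections. So a subsequence converges, smoothly on compact sets, to a
parallel hyper-Hermitian form $h\neq0$ with $\varphi\ge0$.

The issue is whether $\varphi$ has zeros. Such zero sets are instances of the curved
orbits of \cite{CGH}.

\begin{prop}\label{zeros}
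If $\varphi$ vanishes somewhere, then $\epsilon=+$ and $(M,Q)\simeq\H P^n$.
\end{prop}

\begin{proof}
A zero $u$ of $\varphi$ is a minimum. By \eqref{hess}, $h\ge0$ and $\xi(u)$ lies in the
parallel distribution $N=\ker h$. The covariant derivative of the section
$\xi\bmod N$ of $T\U/N$ is the projection $T\U\to T\U/N$. So this section vanishes
transversally at $u$.

Let $\epsilon\ne+$. With respect to an auxiliary metric, $h_k$ has exactly four
positive eigenvalues. Hence $h$ has real rank four. Let $N_k$ be the sum of the
remaining eigenspaces of $h_k$. Then $h_k\le0$ on $N_k$, and $N_k\to N$ smoothly near
$u$. Transversal zeros are stable, so $\xi\in N_k$ at some point for large $k$. At this
point $\varphi_k\le0$, a contradiction.

Let $\epsilon=+$. The distribution $N$ is integrable and $h$ descends to a
hyper-K\"ahler metric on each local leaf space. The field $\xi$ descends to a homothety
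whose covariant derivative is the identity. A metric is flat near a zero of such a
field, because the flow contracts a neighbourhood to the zero and rescales the norm of
the curvature. Hyper-K\"ahler metrics are real analytic and $\U$ is connected. So the
bundle $T\U/N$, which has positive rank, is flat on all of $\U$.

The orbits of $I\xi$ close up at time $\pi$, and they generate the fundamental group of
the fibre $\H^*/\pm1$. Since $\hat\nabla(I\xi)=I$, the holonomy along such an orbit is
$e^{-\pi I}=-1$. By flatness of $T\U/N$ the orbit is not contractible in $\U$. Positive
quaternion K\"ahler manifolds are simply connected \cite{S1}. It follows that the
structure group of $Q$, and so of $Q_k$ for large $k$, lifts to $Sp(1)$. By Salamon's
theorem \cite{S1} this forces $(M,Q_k)\simeq\H P^n$.

The connections $\hat\nabla_k$ are then flat, and so is their limit. Since $M$ is closed
and simply connected, the developing map $(M,Q)\to\H P^n$ is an isomorphism.
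\end{proof}

\begin{prop}\label{closedpm}
The sets $\Q^\pm$ are closed.
\end{prop}

\begin{proof}
By Proposition \ref{zeros} we may assume $\varphi>0$. The form $g_h=\lim g_{h_k}$ is
semi-definite of sign $\epsilon$. For large $k$ the bundles $Q_k$ and $Q$ are isomorphic,
so $p_1(Q)^n\ne0$. By \eqref{p1} the form $g_h$ is definite. Thus $\epsilon g_h$ is a
quaternion K\"ahler metric, with scalar curvature of sign $\epsilon$.
\end{proof}

\begin{prop}\label{limit0}
Let $\epsilon=0$. There is a finite Galois cover $\hat M\to M$ on which, along a
subsequence, $Q_k$ is spanned by a hyper-K\"ahler triple $(I_k,J_k,K_k)$ converging to a
hypercomplex triple $(I,J,K)$. The latter spans $Q$, and its Obata connection is the lift
of $\nabla^h$.
\end{prop}

\begin{proof}
By the Cheeger--Gromoll theorem \cite{B}, $\pi_1(M)$ has a normal free abelian subgroup
$\Gamma$ of finite index. Put $\hat M=\tilde M/\Gamma$. For each $k$ we have a Riemannian
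splitting $\tilde M=\R^b\times X$ with $X$ compact, and $Q_k$ has a parallel frame on
$\tilde M$. If $b=0$, then $\Gamma$ is trivial. Otherwise $\Gamma$ acts on $\R^b$ as an
abelian crystallographic group, hence by translations. An element of $Q_k$ is determined
by its restriction to $T\R^b$, so $\Gamma$ fixes the frame. Thus the frame descends to
$\hat M$.

By Proposition \ref{zeros} we have $\varphi>0$, so $\nabla^{h_k}\to\nabla^h$. A
subsequence of the frames converges to a frame of $Q$ that is parallel for the
torsion-free connection $\nabla^h$.
\end{proof}

It remains to show that this limit is hyper-K\"ahler. The metrics themselves could
collapse, so we construct the limit metric by a different method.

\section{Hypercomplex manifolds of Fujiki class}\label{S4}

In this section we prove Theorem \ref{ThB}. Put $X=(M,I)$ and $N=2n=\dim_\C X$, and let
$\nabla$ be the Obata connection. Types of forms refer to $I$. We first construct a
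positive functional $\tau$ on $H^2(M)$. We then take the $(1,1)$-class of largest volume
with $\tau$ fixed, and show that its singular Ricci-flat metric is the one we seek.

The manifold $X$ satisfies the $\partial\db$-lemma and has $c_1=0$. So its canonical
bundle is torsion \cite{T1}. A parallel metric on a finite Galois cover can be averaged.
We may therefore assume that $X$ has a holomorphic volume form $\Theta$.

\subsection{Traces}

For a metric $g$ with orthonormal frame $e_i$, an endomorphism $A$ and a 2-form $\alpha$
put
$$
\tr^g_A\alpha=\sum_i\alpha(e_i,Ae_i).
$$
Let $K\cdot$ be the derivation of the exterior algebra that extends
$\theta\mapsto\theta\circ K$. It equals $D+\bar D$, where the derivation $D$ has bidegree
$(-1,1)$. Since $D$ is parallel, kills $(0,1)$-forms, and $\nabla$ is torsion-free, $D$
commutes with $\db$. This holds on currents as well.

For a hyper-Hermitian metric, $\tr_I$ sees only the $(1,1)$-part of a form, while $\tr_J$
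and $\tr_K$ see only the other parts. We have $\tr_K=i\tr_J$ on $(2,0)$-forms and
$\tr_K=-i\tr_J$ on $(0,2)$-forms. Also $\tr_A(K\cdot\alpha)=\tr_{KA-AK}\alpha$ for
$A=I,J,K$. For $\sigma$ of type $(2,0)$ and $\alpha$ of type $(1,1)$ this gives
\begin{equation}\label{trD}
\tr_I D\sigma=2\tr_J\sigma,\qquad \tr_JD\alpha=-\tr_I\alpha .
\end{equation}

\subsection{A positive functional}

Choose a modification $W_0\to X$ with a K\"ahler form $\omega_1$. It is an isomorphism
over an open set $U_0\subset X$ whose complement is analytic of codimension $\ge2$. On
$U_0$ let $g_1$ be the K\"ahler metric and put $g_0=g_1+g_1(J\cdot,J\cdot)$. This
averaging is taken from \cite{V1}. The next lemma adapts results of \cite{V2,GV} on
smooth HKT metrics to the singular metric $g_0$.

\begin{lem}\label{tau}
There is a positive volume form $\mu$ on $U_0$ such that the integrals
$\tau_A(\alpha)=\int_{U_0}\tr^{g_0}_A\alpha\;\mu$, $A=I,J,K$, converge for smooth 2-forms
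$\alpha$ on $M$ and vanish on exact forms. The real functional $\tau=\tau_I+\tau_J$ on
$H^2(M)$ satisfies
\begin{equation}\label{mass}
\tau[S]\ge\int_{U_0}\tr_I^{g_0}S\;\mu>0
\end{equation}
for every nonzero closed positive $(1,1)$-current $S$ on $X$.
\end{lem}

\begin{proof}
The $(2,0)$-form $\Omega=g_0(J\cdot,\cdot)+ig_0(K\cdot,\cdot)$ satisfies
$\bar\Omega=-2D\omega_1$. Since $D^2\omega_1=0$, the form $\bar\Omega^{n-1}$ is a constant
multiple of $D^{n-1}(\omega_1^{n-1})$. The push-forward of $\omega_1^{n-1}$ to $X$ is a
closed current with integrable coefficients. Hence $\Omega^{n-1}\wedge\bar\Theta$ is a
closed current with integrable coefficients.

Write $\Omega^n\wedge\bar\Theta=u\mu$ with $\mu>0$ and $|u|=1$. Changing the
hyper-Hermitian metric multiplies $\Omega^n$ by a positive function, so $u$ is smooth on
all of $M$. For every 2-form $\alpha$,
\begin{equation}\label{wedge}
8n\,\alpha\wedge\Omega^{n-1}\wedge\bar\Theta=(\tr^{g_0}_J\alpha-i\tr^{g_0}_K\alpha)\,u\mu .
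\end{equation}
Taking for $\alpha$ the $(2,0)$-form of a smooth hyper-Hermitian metric, we see that
$g_0^{-1}\ot\mu$ is integrable.

For a 1-form $\theta$ put $\delta\theta=\sum(\nabla_{e_i}\theta)(e_i)$, with $e_i$
orthonormal for $g_0$, and write $\theta A=\theta\circ A$. Then
$\tr^{g_0}_Ad\theta=2\delta(\theta A)$ for $A=I,J,K$. Integrate \eqref{wedge} with
$\alpha=d\theta$ and put $\phi=\theta J$. We get $\int\delta(\phi+i\phi I)\,u\mu=0$ for
all smooth complex 1-forms $\phi$. Let $du=iu\nu$, so that $\nu$ is real and closed, and
take $\phi=\bar u\psi$ with $\psi$ real. The real and imaginary parts are
$$
\int\bigl(\delta\psi+\langle\nu,\psi I\rangle\bigr)\mu=0,\qquad
\int\bigl(\delta(\psi I)-\langle\nu,\psi\rangle\bigr)\mu=0 .
$$
For $\psi=\nu$ we have $2\delta(\nu I)=\tr^{g_0}_Id\nu=0$, so the second identity gives
$\nu=0$. The first now shows that all $\tau_A$ vanish on exact forms. We rescale $\Theta$
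so that $u=1$.

Let $\alpha$ be of type $(1,1)$. By \eqref{trD} and the conjugate of \eqref{wedge}, the
form $\tr^{g_0}_I\alpha\,\mu$ is a constant multiple of
$D\alpha\wedge(D\omega_1)^{n-1}\wedge\Theta$, hence of
$D^n(\alpha\wedge\omega_1^{n-1})\wedge\Theta$. As $D$ is a derivation that kills forms of
top degree, we obtain
$$
\tr^{g_0}_I\alpha\;\mu=\alpha\wedge\gamma,\qquad
\gamma=\mathrm{const}\cdot\omega_1^{n-1}\wedge D^n\Theta .
$$
The form $\gamma$ extends smoothly to $W_0$. It is $\db$-closed and nonnegative, hence
real and closed. Pairing it with the pull-back of $S$ gives the first inequality in
\eqref{mass}. The second holds since $S$ has no mass on analytic sets of codimension
$\ge2$.
\end{proof}

By type, $\tau$ also vanishes on $\db$-exact forms of bidegrees $(1,1)$ and $(0,2)$. So it
can be evaluated on Dolbeault classes, compatibly with the Hodge decomposition. By
\eqref{trD},
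\begin{equation}\label{tauD}
\tau(D\sigma)=2\tau(\sigma)\ \text{ on }H^{2,0}(X),\qquad
\tau(D\alpha)=-\tau(\alpha)\ \text{ on }H^{1,1}(X).
\end{equation}

\subsection{The extremal class}

We use three results.

(a) \cite[Theorem 1.1]{HX} Let $W$ be a compact K\"ahler manifold, $A$ a K\"ahler class
and $\Delta$ a simple normal crossing divisor with coefficients in $[0,1)$. If
$K_W+\Delta+A$ is big, it has a good log terminal model. Consequently there are a
bimeromorphic map $W\dashrightarrow Y$ that extracts no divisors, onto a normal compact
K\"ahler space, and a K\"ahler class $\kappa_Y$ on $Y$ with the following property. On a
common resolution $a:W'\to W$, $q:W'\to Y$ we have $a^*(K_W+\Delta+A)=q^*\kappa_Y+G_0$,
where $G_0$ is an effective $q$-exceptional divisor.

(b) \cite{T2} On a compact K\"ahler $N$-fold the volume function is $C^1$ on the big cone.
Its derivative at a nef and big class $P$ is $NP^{N-1}$. Recall also that $\vol$ is
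continuous, is invariant under modifications, and that $\vol^{1/N}$ is concave on the big
cone \cite{Bou}.

(c) \cite{EGZ}, \cite[Theorem A]{CGGN} Let $Y$ be a compact K\"ahler space with canonical
singularities and trivial canonical sheaf. Each K\"ahler class contains a positive
current with bounded potentials that is a Ricci-flat K\"ahler metric on $Y_{\rm reg}$. Its
volume form is a multiple of that given by the holomorphic volume form. All holomorphic
tensors on $Y_{\rm reg}$ are parallel for it.

Singular K\"ahler models of Fujiki manifolds with $c_1=0$ were used in \cite{BCDG}. The
choice of the class by maximising the volume follows \cite{LX}.

\begin{prop}\label{extremal}
There are a space $Y$ as in {\rm(c)} and a bimeromorphic map $X\dashrightarrow Y$ that
extracts no divisors, with the following properties. For some metric $g$ as in {\rm(c)},
with K\"ahler form $\omega$, let $U\subset U_0$ be a dense Zariski open set identified with
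a subset of $Y_{\rm reg}$. Let $dV$ be the probability measure proportional to
$\Theta\wedge\bar\Theta$. Then
\begin{enumerate}
\item $\int_U\tr^g_I\alpha\,dV=\tau(\alpha)$ for smooth $\db$-closed $(1,1)$-forms $\alpha$
on $X$;
\item $\int_U\tr^g_IS\,dV\le\tau[S]$ for closed positive $(1,1)$-currents $S$ on $X$;
\item $\omega|_U$ extends by zero to a closed positive current on $X$ with
$\tau[\omega]\le4n$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{mass} the pseudo-effective classes with $\tau=1$ form a compact set. So
$\vol/\tau^N$ attains its maximum at some big class $\kappa$.

There is a modification $\pi:W\to X$ with $W$ K\"ahler and $\pi^*\kappa=A+\Delta$, where
$A$ is K\"ahler and $\Delta\ge0$ has simple normal crossings \cite{Bou}. After scaling
$\kappa$, the coefficients of $\Delta$ are less than $1$. The divisor $F$ of $\pi^*\Theta$
is effective and its support is the exceptional divisor. Apply (a) to
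$K_W+\Delta+A=\pi^*\kappa+F$, with $W'$ K\"ahler. Put $r=\pi a$ and $P=q^*\kappa_Y$. Then
$$
r^*\kappa=P+G,\qquad G=G_0-a^*F .
$$
Here $-G$ is $r$-nef and $r_*G\ge0$. The negativity lemma \cite[\S2.2]{HX} gives $G\ge0$.
So both $G$ and $a^*F$ are $q$-exceptional. Thus $X\dashrightarrow Y$ extracts no
divisors. Hence $\Theta$ trivialises the canonical sheaf of $Y$. It is holomorphic on $W'$,
so $Y$ has canonical singularities.

We have $P^{N-1}\cdot G=0$. By (b), the concave nondecreasing function
$\vol(P+tG)^{1/N}$, $t\ge0$, has zero derivative at $0$, so it is constant. For any real
class $\alpha$ we have $\vol(P+G+t\,r^*\alpha)\ge\vol(P+t\,r^*\alpha)$, with equality at
$t=0$. Therefore the derivative of $\vol$ at $\kappa$ in the direction $\alpha$ is
$NP^{N-1}\cdot r^*\alpha$. Maximality of $\kappa$ gives
$$
\frac{P^{N-1}\cdot r^*\alpha}{P^N}=\frac{\tau(\alpha)}{\tau(\kappa)} .
$$
Rescale $\kappa$, and with it $P$ and $G$, so that $\tau(\kappa)=4n$. Let $\omega$ be the
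Ricci-flat current in $\kappa_Y$. On $U$ we have
$4n\,\alpha\wedge\omega^{N-1}=\tr^g_I\alpha\;\omega^N$, and $\omega^N=P^N dV$.

The current $q^*\omega$ has bounded potentials. So its Bedford--Taylor power
$(q^*\omega)^{N-1}$ is closed, represents $P^{N-1}$ and has no mass on proper analytic
subsets. This gives (1). The product $r^*S\wedge(q^*\omega)^{N-1}$ is a positive measure of
mass $P^{N-1}\cdot r^*[S]$, which gives (2).

Finally $\omega|_U$ is the restriction of the closed positive current
$r_*(q^*\omega+[G])\in\kappa$. Its extension by zero is closed by the Skoda--El Mir
theorem, and the difference of the two currents is positive. Now (3) follows from
\eqref{mass}.
\end{proof}

\subsection{Recovering the hypercomplex structure}

By Hodge symmetry $H^{N-2,N}(X)=H^0(X,\Omega_X^{N-2})\wedge\bar\Theta$. Contraction with
$\Theta$ identifies holomorphic $(N-2)$-forms with holomorphic bivectors. So by duality
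there is a holomorphic bivector $\beta$ on $X$ such that
$\tau(\sigma)=\int\langle\beta,\sigma\rangle dV$ on $H^{2,0}(X)$.

Since no divisors are extracted, $\beta$ defines a holomorphic tensor on $Y_{\rm reg}$. It
is parallel by (c). Hence there is a parallel $g$-skew endomorphism $B$ on $Y_{\rm reg}$,
anticommuting with $I$, with $\tr^g_B=\langle\beta+\bar\beta,\cdot\rangle$. Thus
\begin{equation}\label{tauB}
\tau[\psi]=\int_U\tr^g_B\psi\;dV
\end{equation}
for holomorphic 2-forms $\psi$, for $\db$-closed $(0,2)$-currents with integrable
coefficients, and for their conjugates.

\begin{prop}\label{Bsq}
We have $B^2=-1$. The form $g(B\cdot,\cdot)$ is the real part of a holomorphic 2-form on
$X$.
\end{prop}

\begin{proof}
Let $\lambda^2\ge0$ be an eigenvalue of $-B^2$, and let $\Pi$ be the orthogonal projection
to its eigenspace. It is parallel and commutes with $I$ and $B$. Let $m=\rank\Pi>0$.
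Consider the parallel forms
$$
S=g(I\Pi\cdot,\cdot),\qquad \rho=g(B\Pi\cdot,\cdot).
$$

We have $0\le S\le\omega$, so $S$ and $\omega-S$ extend by zero to closed positive currents
on $X$. Proposition \ref{extremal}(2) gives $\tau[S]\ge m$ and $\tau[\omega-S]\ge4n-m$. By
part (3), $\tau[S]=m$. Since $K\cdot S=DS+\overline{DS}$, formulae \eqref{tauD} and
\eqref{tauB} give
\begin{equation}\label{one}
\int_U\tr^g_B(K\cdot S)\,dV=-2m .
\end{equation}

The form $\rho$ is the real part of a parallel, hence holomorphic, $(2,0)$-form $\sigma$ on
$Y_{\rm reg}$. As $Y$ has rational singularities, $\sigma$ extends to $W'$ \cite{KS} and so
descends to $X$. By \eqref{tauB}, $\tau(\rho)=\lambda^2m$. The form $D\sigma$ is smooth and
$\db$-closed on $X$, with real part $K\cdot\rho$. Proposition \ref{extremal}(1) and
\eqref{tauD} give
\begin{equation}\label{two}
\int_U\tr^g_I(K\cdot\rho)\,dV=2\lambda^2m .
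\end{equation}

For $g$-skew endomorphisms $A,C$ one has
$\tr^g_A\bigl(K\cdot g(C\cdot,\cdot)\bigr)=-2\tr(ACK)$. So the integrands in \eqref{one} and
\eqref{two} are $-2\tr(BI\Pi K)$ and $-2\tr(IB\Pi K)$. They are opposite, hence
$\lambda^2=1$. Thus $\Pi=1$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThB}]
We use the equality case of Wirtinger's inequality, as in Lichnerowicz's theorem on the
energy of holomorphic maps. Let $\rho=g(B\cdot,\cdot)=\operatorname{Re}\sigma$, and let
$e_i$ be orthonormal for $g_0$. By \eqref{tauB},
$$
\int_U\sum_ig(Be_i,Je_i)\,\mu=\tau(\rho)=4n .
$$
By \eqref{mass} and Proposition \ref{extremal}(3),
$$
\int_U\sum_ig(e_i,e_i)\,\mu=\int_U\tr^{g_0}_I\omega\;\mu\le4n .
$$
The endomorphism $B$ is $g$-orthogonal and the frame $Je_i$ is $g_0$-orthonormal.
Therefore
$$
\int_U\sum_i|Be_i-Je_i|_g^2\,\mu=2\int_U\sum_i\bigl(g(e_i,e_i)-g(Be_i,Je_i)\bigr)\mu\le0 .
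$$
So $B=J$ on $U$, and $g=\rho(\cdot,J\cdot)$ extends smoothly to $M$ as a semi-definite form.
The form $\sigma^n$ is a nonzero holomorphic section of the trivial canonical bundle, so it
vanishes nowhere. Hence $g$ is a Riemannian metric on $M$. Its Levi-Civita connection
preserves $I$ and $J$ on the dense set $U$, and so everywhere.
\end{proof}

\section{Connected components and symmetries}\label{S5}

The last ingredient is a theorem of Liu and Shen \cite{LS}, see also \cite{Li}. It states
that if one fibre of a proper holomorphic submersion with connected base and fibres is
K\"ahler with zero real first Chern class, then all fibres are of Fujiki class.

\begin{proof}[Proof of Theorem \ref{ThA}]
By Propositions \ref{rigid} and \ref{closedpm} the sets $\Q^\pm$ are open and closed. Each
orbit in $\Q^\pm$ of the group of diffeomorphisms isotopic to the identity is open by
Proposition \ref{rigid}. It is therefore also closed, and being connected it is a component
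of $\Q(M)$.

The set $\Q^0$ is open by Proposition \ref{open0}. Let $Q$ be a limit of structures in
$\Q^0$, and take $\hat M$ and the triples from Proposition \ref{limit0}. For large $k$ the
K\"ahler manifold $(\hat M,I_k)$ is a fibre of the Kuranishi family of $(\hat M,I)$. It lies
over an irreducible component of the base that passes through the origin. Pull the family
back to a resolution of this component and apply \cite{LS}. We find that $(\hat M,I)$ is of
Fujiki class.

By Theorem \ref{ThB} the triple $(I,J,K)$ is hyper-K\"ahler. Its Obata connection is lifted
from $M$. So the average of the metric over the deck group is parallel as well, and
$Q\in\Q^0$.
\end{proof}

\begin{proof}[Proof of the Corollary]
For $\epsilon=\pm$ the structures $Q$ and $Q'$ are isomorphic. On a closed quaternion
K\"ahler manifold of nonzero scalar curvature other than $\H P^n$, all quaternionic vector
fields are Killing \cite{AM}. For $\epsilon=-$ they vanish by Bochner's theorem. For
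$\epsilon=+$ the list of Wolf spaces \cite[Table 1]{KW} gives the bound $n^2+4n+3$, which is
attained on $\mathrm{Gr}_2(n+2,\C)$.

For $\epsilon=0$ we have $Q'\in\Q^0$. Pass to a hyper-K\"ahler cover. The connecting map of
\eqref{seq} in degree zero is injective, since the Kodaira--Spencer class of $f$ vanishes on
no fibre. So quaternionic vector fields are holomorphic for every complex structure of the
twistor family, and hence parallel. Conversely, parallel fields preserve $Q'$. Thus
$\sym(M,Q')$ is abelian of dimension $b_1(M)$.
\end{proof}

\begin{rk}\rm
In the hypercomplex setting the deformation need not be quaternionic. By Theorem \ref{ThB}
and \cite{LS}, a compact hypercomplex manifold is hyper-K\"ahler as soon as $(M,I)$ belongs
to a connected holomorphic family with one K\"ahler fibre. Theorem \ref{ThA} gives no
information on the other components of $\Q(M)$. In particular, it does not decide whether
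$\H P^n$ carries a non-standard quaternionic structure.
\end{rk}

\end{document}
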